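\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\mc}{\mathcal}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Sec}{\operatorname{Sec}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\un}{\mathrm{un}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Conj}[Thm]{Conjecture}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\title{Sections of very general Fano complete intersection fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a very general family over $\PP^1$ of Fano complete intersections in $\PP^n$ of dimension at least two, whose equations have coefficients of degree $a\geq 2n+2$. We prove that in every height the space of sections is a normal local complete intersection of the expected dimension, and that it is irreducible whenever this dimension is positive. There is no condition on the Fano index. For these fibrations, the predictions of Geometric Manin's Conjecture on dimension and irreducibility therefore hold in all heights, without removing an exceptional set.
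\end{abstract}

\maketitle

\section{Introduction}
Batyrev's heuristic for counting rational points over function fields leads to the following statement, which is part of Geometric Manin's Conjecture.

\begin{Conj}[{\cite[Section 1.1]{LT1}, see also \cite[Conjectures 4.13 and 4.14]{LT2}}]
\label{GMC}
Let $X\to\PP^1$ be a complex Fano fibration with $X$ smooth. There is a proper closed subset of $X$ such that every component of the space of sections whose members are not all contained in it has the expected dimension. After discarding the components that come from the exceptional set, each sufficiently positive nef class of sections is represented by exactly $|\operatorname{Br}(X)|$ components.
\end{Conj}

The first assertion was proved by Lehmann, Riedl and Tanimoto \cite{LRT}. A finer problem is to find all the components of the space of sections in every height. For a constant family of general hypersurfaces this is the subject of the Coskun--Harris--Starr conjecture \cite{CS}, which Riedl and Yang proved in index at least three \cite{RY}, following \cite{HRS}. For nonconstant families, Lehmann and Tanimoto solved it for several particular del Pezzo fibrations \cite{LT1}. Their method requires a separate analysis of the sections of small height in each example. Fibrations in quadric surfaces and quartic del Pezzo surfaces are studied in \cite{HT1,HT2,Ta}.

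We solve this problem for very general Fano complete intersections of every type in dimension at least two, once the coefficients have large degree. Fix $d_1,\ldots,d_c\geq 2$ and $n\geq c+2$, and set
\[
r=n+1-\sum_j d_j,\qquad d=\max_j d_j .
\]
We assume the Fano condition $r\geq 1$. A tuple $F=(F_1,\ldots,F_c)$ of forms of bidegrees $(a,d_j)$ defines $X_F\subset\PP^1\times\PP^n$. The \emph{height} of a section of $X_F\to\PP^1$ is its degree in $\PP^n$. The scheme $\Sec_e(F)$ of sections of height $e$ has expected dimension
\[
\delta_e=re+n-c(a+1).
\]

\begin{Thm}
\label{main}
Suppose $a\geq n+d+2$ and the coefficients of $F$ are algebraically independent over $\mathbb{Q}$. For every $e\geq 0$ the following hold.
\begin{enumerate}
\item If $\delta_e<0$, then $\Sec_e(F)$ is empty.
\item If $\delta_e=0$, then $\Sec_e(F)$ consists of $\prod_j d_j^{\,a+d_je+1}$ reduced points.
\item If $\delta_e>0$, then $\Sec_e(F)$ is a nonempty, irreducible, normal local complete intersection of dimension $\delta_e$. Its singular locus has codimension at least $\lfloor (a-n-d+4)/3\rfloor$.
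\end{enumerate}
\end{Thm}

By the Lefschetz theorem, $\operatorname{Br}(X_F)=0$ and the class of a section is determined by its height. So the entire space of sections has the dimension and the number of components predicted by Conjecture \ref{GMC}, as soon as its expected dimension is positive. The theorem also shows that the smallest $\CC(t)$-point of $F=0$ has height exactly $\lceil (c(a+1)-n)/r\rceil$, which is the upper bound given by the proof of Tsen's theorem.

Two other methods apply in high dimension. Rational simple connectedness \cite{dJHS} requires $\sum d_j^2\leq n$. The circle method \cite{BV,BVY} classically requires exponentially many variables, and Hase-Liu has recently reduced this to a quadratic number for Birch's theorem over function fields \cite{HL}. Theorem \ref{main} only needs $\sum d_j\leq n$. It includes index one, for example cubic surfaces, quartic del Pezzo surfaces and quartic threefolds.

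Some generality of $F$ is necessary, since a line defined over $\CC(t)$ contributes families of dimension $2e+O(1)$. The assumption $n\geq c+2$ is also necessary, since the sections of a given height of a conic bundle can fall into several numerical classes. We do not claim that the bound on $a$ is optimal.

\subsection{Methods}
We embed $\Sec_e(F)$ in the projective scheme $Q_e(F)$ of all polynomial solutions of degree at most $e$. A specialization to the classical normic forms (see \cite{Lang}) shows that $Q_e(F)$ is a complete intersection. The main point is to bound its singular locus. We regard sections as rational curves on the universal complete intersection, so that, as in \cite{RY}, they may deform together with $F$. The curves that are not free lie in a proper closed subset $Z$. We degenerate $F$ in such a way that every section splits off a section of another very general fibration. If the original section lies in $Z$, the piece that splits off has unexpectedly large height, and too little height is left for the rest to move in a large family.

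Hartshorne's connectedness theorem then settles the case $r\geq 3$. When $r\leq 2$, it shows that each component contains in its closure a section of smaller height with a line or a conic attached. We finish with an induction of the kind introduced in \cite{HRS}.

\subsection{Outline}
Section \ref{Dim} contains the dimension estimates, which give normality. Section \ref{Irr} proves irreducibility. Theorem \ref{main} is the combination of Corollary \ref{normal} and Theorem \ref{irred}.

\section{Conventions}
The ground field is $\CC$. Our assumptions imply $n\geq 3$ and $2c\leq n$. We use the following notation.
\begin{enumerate}
\item $W_m=H^0(\PP^1,\OO(m))$ is identified with the polynomials of degree at most $m$ in $t$, and $H_l=H^0(\PP^n,\OO(l))$.
\item $A_m=\bigoplus_j W_m\otimes H_{d_j}$ and $\delta(m,e)=re+n-c(m+1)$. Thus $F\in A_a$ and $\delta_e=\delta(a,e)$.
\item $U_e\subset\PP(W_e^{n+1})$ is the open set of tuples with no common zero on $\PP^1$. It is the space of maps $\PP^1\to\PP^n$ of degree $e$.
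\item $Q_e(F)\subset\PP(W_e^{n+1})$ is cut out by the $\sum_j(a+d_je+1)$ coefficients of the polynomials $F_j(t,x(t))$, so that $\Sec_e(F)=Q_e(F)\cap U_e$.
\item $M_l=\ker(H_l\otimes\OO_{\PP^n}\to\OO(l))$ and $M=\bigoplus_j M_{d_j}$.
\item $\Pi=\prod_j\PP(H_{d_j})$, and $\mc X\subset\Pi\times\PP^n$ is the universal complete intersection. It is the fiber product of the bundles $\PP(M_{d_j})$ over $\PP^n$, hence smooth. \emph{Invariant} means invariant under $GL_{n+1}$.
\item $\mc M_e$ is the scheme of maps $\PP^1\to\mc X$ of multidegree $(a,\ldots,a;e)$. It maps to $\prod_j\PP(W_a\otimes H_{d_j})$, with fiber $\Sec_e(F)$ over a general $F$.
\end{enumerate}
Removing the common factor of a tuple gives a decomposition of sets
\begin{equation}
\label{strata}
Q_e(F)=\coprod_{k=0}^{e}\Sec_{e-k}(F)\times\PP(W_k).
\end{equation}
A set of negative dimension is understood to be empty.

A complex point $b$ of a variety $B$ over $\Qb$ is \emph{generic} if it lies on no proper closed subset defined over $\Qb$. The hypothesis of Theorem \ref{main} says that $F\in A_a$ is generic. Let $Y\to B$ be a morphism of finite type over $\Qb$, and let $b$ be generic. We will use two standard facts.
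\begin{itemize}
\item[(G1)] If $Y$ is smooth, so is $Y_b$.
\item[(G2)] If $Y$ is irreducible and $Y_b\neq\emptyset$, then $Y_b$ has pure dimension $\dim Y-\dim B$, and $\operatorname{Aut}(\CC/\Qb(b))$ permutes its components transitively. Every nonempty open subset of $Y$ defined over $\Qb$ meets $Y_b$ in a dense set.
\end{itemize}

A map $\sigma:\PP^1\to\mc X$ is \emph{free} if $\sigma^*T_{\mc X}$ is globally generated, and \emph{very free} if it is ample. We recall the following from \cite[II.3]{Ko}. The space of maps and its evaluation morphism are smooth along free maps. The non-free maps of a fixed multidegree have their images in a proper closed subset. A very free map can be deformed to meet any given dense open set while the image of one point stays fixed.

\section{Dimension}
\label{Dim}
Let $Z\subset\mc X$ be closed. For $G\in A_m$ and a tuple $x$ of polynomials, we say that $(G,x)$ \emph{lies in $Z$} if $\Phi(G(t),x(t))$ vanishes identically for every multihomogeneous $\Phi$ in the ideal of $Z\subset\Pi\times\PP^n$. This condition implies $G_j(t,x(t))=0$. It is unchanged when $x$ or $G$ is multiplied by a nonzero polynomial. In this section we prove the following.

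\begin{Thm}
\label{dimthm}
Let $F\in A_a$ be generic and let $e\geq 0$.
\begin{enumerate}
\item If $a\geq d-1$, then $Q_e(F)$ is empty for $\delta_e<0$, and is a complete intersection of dimension $\delta_e$ for $\delta_e\geq 0$.
\item Let $Z\subsetneq\mc X$ be closed, invariant and defined over $\Qb$. If $s\geq 2$ is an integer and $a\geq n+d+3s-4$, then the set of $x\in Q_e(F)$ such that $(F,x)$ lies in $Z$ has dimension at most $\delta_e-s$.
\end{enumerate}
\end{Thm}

\subsection{Normic forms}
\begin{proof}[Proof of Theorem \ref{dimthm}(1)]
By counting equations and by semicontinuity, it is enough to find one $F^0\in A_a$ with $\dim Q_e(F^0)\leq\delta_e$. Call the coordinates on $\PP^n$
\[
y_{j,l}\quad(1\leq j\leq c,\ 0\leq l<d_j)\qquad\text{and}\qquad z_1,\ldots,z_r.
\]
Choose disjoint sets $T_j\subset\CC$ with $|T_j|=a-d_j+1$, and let $T$ be their union. Then $\delta_e=r(e+1)-|T|-1$. Choose a map $\nu:T\to\{1,\ldots,r\}$ whose fibers differ in size by at most one. Put $P_j=\prod_{\tau\in T_j}(t-\tau)$ and
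\[
F^0_j=P_j\sum_{l=0}^{d_j-1}t^l\,y_{j,l}^{d_j}+\sum_{\tau\in T_j}\frac{P_j}{t-\tau}\,z_{\nu(\tau)}^{d_j}.
\]
Let $(y,z)\in W_e^{n+1}$ be a solution. Setting $t=\tau$ gives $z_{\nu(\tau)}(\tau)=0$ for all $\tau\in T$. By the choice of $\nu$, these conditions define a subspace $L\subset W_e^r$ of dimension $\max(0,\delta_e+1)$. If $z=0$, then $\sum_l t^ly_{j,l}^{d_j}=0$ for each $j$. The nonzero terms of this sum have distinct degrees modulo $d_j$, so $y=0$. Hence the linear projection $(y,z)\mapsto z$ is a finite morphism $Q_e(F^0)_{\rm red}\to\PP(L)$.
\end{proof}

\subsection{Syzygy bundles}
For $f\in U_e$ write $f^*M_1=\bigoplus_{i=1}^n\OO(-b_i)$. Then $b_i\geq 0$ and $\sum b_i=e$. Let $b(f)=\max b_i$. We call $f$ \emph{balanced} if the $b_i$ differ by at most one, in which case $b(f)=\lceil e/n\rceil$. Part (3) of the next lemma is the well-known count for the splitting strata of the restricted tangent bundle.

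\begin{Lem}
\label{syz}
Let $f\in U_e$, $l\geq 1$ and $m\geq 0$.
\begin{enumerate}
\item Every summand of $f^*M_l$ has degree at least $-b(f)$.
\item $h^1(f^*M_l\otimes\OO(m))\leq l\sum_i\max(0,b_i-m-1)$.
\item For any $J\subset\{1,\ldots,n\}$, the locus in $U_e$ of splitting type $(b_i)$ has codimension at least $\sum_{i\in J}(nb_i-e-n+1)$. A general $f$ is balanced.
\end{enumerate}
\end{Lem}

\begin{proof}
Part (1) holds because $M_1\otimes H_{l-1}\to M_l$ is surjective.

For (2) we may assume $e\geq 1$. The left side is the codimension $h_l$ of $B_l=W_m\cdot f^*H_l$ in $W_{m+le}$, and the right side is $lh_1$. Choose $v,w\in f^*H_1$ with no common zero, and let $E$ be the divisor of $v$. For $l\geq 2$ there is an exact sequence
\[
0\to W_{m+(l-1)e}\xrightarrow{\ v\ }W_{m+le}\to H^0(\OO_E)\to 0.
\]
The space $B_l$ contains $vB_{l-1}$ and $w^{l-1}B_1$. The image of the latter in $H^0(\OO_E)$ has codimension at most $h_1$, because $W_{m+e}$ surjects onto $H^0(\OO_E)$ and $w$ is a unit on $E$. So $h_l\leq h_{l-1}+h_1$.

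For (3), let $\mc E=\bigoplus\OO(-b_i)$. The map $f$ is determined by an embedding $\mc E\to H_1\otimes\OO$ up to the free action of $\operatorname{Aut}\mc E$. The locus therefore has dimension at most
\[
(n+1)(e+n)-h^0(\mc{E}nd\,\mc E)=\dim U_e-h^1(\mc{E}nd\,\mc E).
\]
Now $h^1(\mc{E}nd\,\mc E)=\sum_{i\neq i'}\max(0,b_i-b_{i'}-1)$. This is positive for unbalanced types, and $\sum_{i'\neq i}(b_i-b_{i'}-1)=nb_i-e-n+1$ for each $i$.
\end{proof}

\subsection{Sections of small height}
Let $I(m,k)\subset A_m\times U_k$ be the scheme of pairs $(G,f)$ with $f\in\Sec_k(G)$. Its fiber over $f$ is $H^0(f^*M\otimes\OO(m))$.

\begin{Lem}
\label{small}
Suppose $0\leq k\leq nm$.
\begin{enumerate}
\item $I(m,k)$ is irreducible of dimension $N=\dim A_m+\delta(m,k)$.
\item If $Z\subsetneq\mc X$ is closed and invariant, the pairs lying in $Z$ have codimension at least $m+1-\lceil k/n\rceil$ in $I(m,k)$.
\end{enumerate}
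\end{Lem}

\begin{proof}
Every component has dimension at least $N$, by counting equations. Over the nonempty open set where $b(f)\leq m+1$, Lemma \ref{syz}(1) shows that $I(m,k)$ is a vector bundle of total dimension $N$.

Consider a splitting type for which $J=\{i: b_i\geq m+2\}$ is nonempty. Since $\sum d_j\leq n$, Lemma \ref{syz}(2) shows that over this stratum the fiber dimension goes up by at most $\sum_{i\in J}n(b_i-m-1)$. By Lemma \ref{syz}(3), the stratum has codimension at least
\[
\sum_{i\in J}\bigl(n(b_i-m-1)+nm-k+1\bigr).
\]
Its preimage thus has dimension at most $N-(nm-k+1)<N$. This proves (1).

Put $b_0=\lceil k/n\rceil\leq m$. We have $nm-k+1\geq m+1-b_0$, so for (2) it remains to treat the strata with $b(f)=b$ and $b_0\leq b\leq m+1$. Such a stratum has codimension at least $b-b_0$, because $nb-k-n+1\geq n(b-b_0-1)+1\geq b-b_0$ when $b>b_0$. Fix $f$ in it. By Lemma \ref{syz}(1), a section of $f^*M\otimes\OO(m)$ can take arbitrary values at $m-b+1$ given points. As $GL_{n+1}$ is transitive on $\PP^n$, the set $Z$ contains no fiber of $\mc X\to\PP^n$. Lying in $Z$ therefore imposes a nontrivial closed condition on each of these values. The total codimension is at least $(b-b_0)+(m-b+1)$.
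\end{proof}

\begin{Cor}
\label{tall}
Let $Z$ and $s$ be as in Theorem \ref{dimthm}(2), let $m=n+3(s-1)$, and let $G\in A_m$ be generic. If $f\in\Sec_k(G)$ and $(G,f)$ lies in $Z$, then $rk\geq cm+s$.
\end{Cor}

\begin{proof}
Suppose $rk\leq cm+s-1$. Then $\delta(m,k)\leq n-c+s-1$ and $k\leq cn+(3c+1)(s-1)$. Since $3c+1\leq 2n$, we get $\lceil k/n\rceil\leq c+2(s-1)\leq m$. By Lemma \ref{small}, the pairs lying in $Z$ have codimension at least $n-c+s>\delta(m,k)$. Hence they do not dominate $A_m$.
\end{proof}

\subsection{Degenerating the equations}
\begin{proof}[Proof of Theorem \ref{dimthm}(2)]
Let $m=n+3(s-1)$, so that $a-m\geq d-1$. Let $\mc T\subset A_a\times\PP(W_e^{n+1})$ be the closed set of pairs lying in $Z$. We may assume that its fiber over $F$ is nonempty, say of dimension $\lambda$. By semicontinuity, every fiber of $\mc T\to A_a$ has dimension at least $\lambda$.

Choose $F'\in A_{a-m}$ and $G_0,\ldots,G_{m-1}\in A_0$ jointly generic. For $\eps\in\mathbb{A}^1$ set
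\[
F_\eps(t)=t^mF'(t)+\sum_{l=0}^{m-1}\eps^{m-l}t^lG_l\in A_a.
\]
In the coordinate $w=t/\eps$ we have
\begin{equation}
\label{rescale}
\eps^{-m}F_\eps(\eps w)\equiv G(w):=w^mF'(0)+\sum_{l=0}^{m-1}w^lG_l \pmod{\eps},
\end{equation}
and $G\in A_m$ is generic. The pullback of $\mc T$ to the $\eps$-line has a dominating component $\mc T'$ of dimension at least $\lambda+1$. Its fiber $\mc T'_0$ over $0$ is nonempty and has dimension at least $\lambda$.

Let $x_0\in\mc T'_0$, and let $k$ be the order of vanishing of the tuple $x_0$ at $t=0$. We claim that $rk\geq cm+s$. Take a curve in $\mc T'$ through $x_0$ that is not contained in $\mc T'_0$. A branch of it gives a nonzero $\eps\in\varpi\CC[[\varpi]]$ and a tuple
\[
x(t)=\sum_{l=0}^e\xi_lt^l,\qquad \xi_l\in\CC[[\varpi]]^{n+1},
\]
such that $x$ reduces to $x_0$ and $(F_\eps,x)$ lies in $Z$. In $x(\eps w)$ the coefficient of $w^k$ has valuation $k\operatorname{ord}(\eps)$, and the coefficients of all higher powers have strictly larger valuation. Divide $x(\eps w)$ by the largest possible power of $\varpi$ and reduce modulo $\varpi$. We obtain a nonzero tuple $z(w)$ of degree at most $k$. By \eqref{rescale} and multihomogeneity, $(G,z)$ lies in $Z$. After removing common factors, $z$ is a section of $X_G$ of height at most $k$. The claim follows from Corollary \ref{tall}.

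Let $k_1=\lceil (cm+s)/r\rceil$. By the claim, each $x_0\in\mc T'_0$ has the form $t^{k_1}y$ with $y\in W_{e-k_1}^{n+1}$. As $x_0$ solves the equations $t^mF'$, we have $y\in Q_{e-k_1}(F')$. Part (1), applied to $F'$, gives
\[
\lambda\leq\delta(a-m,e-k_1)=\delta_e+cm-rk_1\leq\delta_e-s.\qedhere
\]
\end{proof}

From now on $a\geq n+d+2$ and $F\in A_a$ is generic.

\begin{Cor}
\label{normal}
The scheme $\Sec_e(F)$ is empty or is a normal local complete intersection of pure dimension $\delta_e$, with singular locus of codimension at least $\lfloor(a-n-d+4)/3\rfloor$. Parts (1) and (2) of Theorem \ref{main} hold.
\end{Cor}

\begin{proof}
Let $Z$ be the closure of the union of the images of the non-free maps in $\mc M_e$. It is a proper invariant subset defined over $\Qb$. By (G1), $\Sec_e(F)$ is smooth at every section that does not lie in $Z$. Apply Theorem \ref{dimthm} with $s=\lfloor(a-n-d+4)/3\rfloor\geq 2$, and then Serre's criterion. If $\delta_e=0$, the strata of \eqref{strata} with $k>0$ are empty. Then $\Sec_e(F)=Q_e(F)$, and B\'ezout's theorem gives the number of points.
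\end{proof}

\section{Irreducible components}
\label{Irr}
It remains to prove the following.

\begin{Thm}
\label{irred}
If $\delta_e\geq 1$, then $\Sec_e(F)$ is nonempty and irreducible.
\end{Thm}

\subsection{Connectedness}
By \eqref{strata} and Theorem \ref{dimthm}(1), the stratum of $Q_e(F)$ with $k$ base points has dimension at most
\begin{equation}
\label{bdim}
\delta_{e-k}+k=\delta_e-(r-1)k.
\end{equation}
In particular $\Sec_e(F)\neq\emptyset$ when $r\geq 2$ and $\delta_e\geq 0$.

\begin{Lem}
\label{hart}
Suppose $\delta_e\geq 1$ and $Q_e(F)$ is reducible. Then the closure in $Q_e(F)$ of any component of $\Sec_e(F)$ contains a subvariety of dimension $\delta_e-1$ disjoint from $\Sec_e(F)$.
\end{Lem}

\begin{proof}
A complete intersection of positive dimension in projective space is connected in codimension one \cite{Ha}. So the closure meets another component of $Q_e(F)$ in dimension $\delta_e-1$. Two components cannot meet inside the normal open subscheme $\Sec_e(F)$.
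\end{proof}

For $r\geq 3$ no such subvariety exists, by \eqref{bdim}. This proves Theorem \ref{irred} in that case. For the rest of the paper we assume $r\in\{1,2\}$ and set
\[
\kappa=2/r,\qquad e_*=n\lceil a/2\rceil .
\]
Note that $\delta_0<0$, and that $\delta_{e_*}\geq n-c\geq 2$ because $2c\leq n$. For $e\leq e_*$, Lemma \ref{small}(1) shows that $I(a,e)$ is irreducible, and hence so is $\mc M_e$.

\subsection{Pairs of sections}
\begin{Prop}
\label{pairs}
If $e\leq e_*$ and $\delta_e\geq 1$, then $\Sec_e(F)$ is irreducible or empty.
\end{Prop}

\begin{proof}
Let $f\neq f'$ in $U_e$ be balanced and put $b=\lceil e/n\rceil$, so that $a-2b\geq -1$. Evaluation at $f'$ gives a nonzero map $\phi:f^*M_1\to\OO(e)$. Its image is $\OO(e)(-E)$ for an effective divisor $E$, whose degree we call $\mu$.

We first show that, for $l\geq 2$, evaluation at $f'$ maps $H^0(f^*M_l\otimes\OO(a))$ onto $H^0(\OO(a+le)(-E))$. It suffices to check that both of the surjections
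\[
f^*M_1\otimes H_{l-1}\otimes\OO(a)\to f^*M_1\otimes\OO(a+(l-1)e)\to\OO(a+le)(-E)
\]
are surjective on global sections. The first has kernel $f^*M_1\otimes f'^*M_{l-1}\otimes\OO(a)$. By the Koszul complex of $\phi$, the kernel of the second is a quotient of $\bigwedge^2f^*M_1\otimes\OO(a+(l-2)e+\mu)$. In both cases all summands have degree at least $a-2b$, so $H^1$ vanishes. It follows that containing both $f$ and $f'$ imposes exactly $2\sum_j(a+d_je+1)-c\mu$ linear conditions on $A_a$.

Next we count the pairs with a given $\mu$. We regard $\phi$ as a section of $\bigoplus\OO(e+b_i)$, where $(b_i)$ is the splitting type of $f$. By the Euler sequence, the linear map sending a tuple $f'\in W_e^{n+1}$ to $\phi$ is surjective. Since $\phi\neq 0$ and $f$ is balanced, $\mu\leq e+b_i+1$ for all $i$. So vanishing on a fixed $E$ imposes $n\mu$ conditions on $f'$. As $E$ moves in $\mu$ parameters, these pairs have codimension at least $(n-1)\mu$.

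Let $I^\circ\subset I(a,e)$ be the open set where $f$ is balanced. The complement of the diagonal in $I^\circ\times_{A_a}I^\circ$ is a union of finitely many strata $J_\mu$. We have shown that $J_0$ is a vector bundle over an open subset of $U_e\times U_e$, and that
\[
\dim J_\mu\leq\dim A_a+2\delta_e-(n-c-1)\mu .
\]
By (G2), $Y=I^\circ_F$ is dense in $\Sec_e(F)$. Suppose it is nonempty. Then $Y\times Y$ has pure dimension $2\delta_e$. Since $n-c\geq 2$ and $\delta_e\geq 1$, the fiber $(J_0)_F$ is dense in it. By (G2) applied to $J_0$, the group $\operatorname{Aut}(\CC/\Qb(F))$ is transitive on the ordered pairs of components of $Y$. It preserves the pairs with equal entries, so $Y$ has only one component.
\end{proof}

\subsection{Lines and conics}
For $1\leq k\leq\kappa$, let $\mc R_k$ be the variety of triples $(h,R,p)$, where $h\in\Pi$, the curve $R$ is a line ($k=1$) or a smooth conic ($k=2$) in the fiber $\mc X_h$, and $p\in R$. We view $R$ as a curve in $\mc X$ and call it \emph{vertical}. The restriction maps $H_{d_j}\to H^0(\OO_R(d_j))$ are surjective. Hence $\mc R_k$ is smooth and irreducible, and
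\[
\dim\mc R_k=\dim\mc X+rk-2 .
\]
The same surjectivity, applied to the normal sequence of $\mc X\subset\Pi\times\PP^n$ restricted to $R$, gives $H^1(T_{\mc X}|_R)=0$.

\begin{Lem}
\label{finite}
The map $\mc R_k\to\mc X$, $(h,R,p)\mapsto(h,p)$, is generically finite onto its image.
\end{Lem}

\begin{proof}
The tangent space to the fiber is the kernel of
\[
H^0(N_{R/\PP^n}(-p))\to\bigoplus_jH^0(\OO_R(d_j)(-p)),
\]
and it suffices to make this map injective for one $h$. For a line it is an arbitrary linear map $\CC^{n-1}\to\CC^{n+1-r}$, and $r\leq 2$.

For a conic we have $\sum d_j=n$. As in the computation for hypersurfaces in \cite[Section 5.1]{Ts}, write $R=\{q=x_3=\cdots=x_n=0\}$ and $h_j=qg_j+\sum_i x_ig_{ji}$. The map becomes
\[
W_3\oplus W_1^{n-2}\to\bigoplus_jW_{2d_j-1},
\]
with matrix entries $g_j|_R$ and $g_{ji}|_R$, which can be chosen freely. Send $W_3$ to the span of $1,t,t^2,t^3$ in the first summand. The remaining monomials of the target form $n-2$ pairs $t^{2l},t^{2l+1}$. Sending one copy of $W_1$ to each pair gives an isomorphism.
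\end{proof}

Thus $\mc R_\kappa\to\mc X$ is dominant. It is \'etale at $(h,R,p)$ exactly when $R$ is free in $\mc X$. We fix a dense invariant open set $\mc X^\circ$, defined over $\Qb$, over which it is finite \'etale. When $r=1$, we write $\mc D\subset\mc X$ for the image of the projective variety $\mc R_1$. It is an invariant divisor defined over $\Qb$.

\subsection{Stable maps}
Let $\mc G_e$ be the projective moduli space of genus zero stable maps to $\PP^1\times\mc X$ that have degree one over $\PP^1$ and multidegree $(a,\ldots,a;e)$ in $\mc X$ \cite{FP}. A point of $\mc G_e$ is a map $\sigma:\PP^1\to\mc X$ with trees of rational curves attached, and $\mc M_e$ is open in $\mc G_e$.

There is a morphism $\mc G_e\to\PP(W_e^{n+1})$ that replaces a tree of degree $k$ in $\PP^n$ by a base point of multiplicity $k$ \cite[Lemma 2.6]{LLY}. In the same way $\mc G_e$ maps to $\prod_j\PP(W_a\otimes H_{d_j})$. In the fiber over $F$ all the trees are contracted in $\Pi$, because $F$ has no base points.

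Let $\mc G_e^{\un}$ be the open set of maps $u$ with no automorphisms and with $H^1(u^*T_{\mc X})=0$. It is smooth, it carries a universal curve, and maps with irreducible domain are dense in it (see \cite{FP} and \cite[II.7]{Ko}). The vanishing of $H^1$ holds whenever it holds on one component of the domain and all other components are free or contracted.

Let $\mc V$ be a connected component of the very free locus of $\mc M_e$. It is smooth, invariant and defined over $\Qb$. Using the smooth map $\ev:\mc V\times\PP^1\to\mc X$, we set
\[
\mc B_k(\mc V)=(\mc V\times\PP^1)\times_{\mc X}\mc R_k .
\]
This scheme is smooth over $\mc R_k$. Attaching $R$ to $\sigma$ gives a morphism $\mc B_k(\mc V)\to\mc G^{\un}_{e+k}$, which we write as $(\sigma,t,R)\mapsto\sigma\cup R$.

We will control the monodromy of lines and conics using the following property, which was studied by Koll\'ar \cite{Ko2}.

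\begin{Def}
A map $\sigma$ is \emph{full} for a dense open set $\Omega\subset\mc X$ if it meets $\Omega$ and $\pi_1(\sigma^{-1}\Omega)\to\pi_1(\Omega)$ is surjective. We call $\mc V$ \emph{full} if, for each dense invariant open set $\Omega$, some member of $\mc V$ is full for $\Omega$.
\end{Def}

The group $\pi_1(\Omega)$ is finitely generated. So fullness of $\sigma$ is witnessed by finitely many loops, and it passes to every map that is uniformly close to $\sigma$ along these loops. If $\sigma$ is full for $\Omega$, it is full for every larger open set.

\begin{Lem}
\label{glue}
Let $\mc V$ be as above.
\begin{enumerate}
\item Suppose $\mc V$ is full. Then $\ev$ has irreducible general fiber, and $\mc B_\kappa(\mc V)$ is irreducible. For general $\sigma\in\mc V$, the pullback of $\mc R_\kappa$ to $\sigma^{-1}(\mc X^\circ)$ is an irreducible curve.
\item If $r=1$, every component of $\mc B_1(\mc V)$ dominates $\mc V$.
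\end{enumerate}
\end{Lem}

\begin{proof}
(1) Let $\Omega'\to\Omega$ be a connected finite \'etale cover of a dense invariant open set. The set of $\sigma\in\mc V$ for which its pullback is nonempty and connected is constructible. It contains a nonempty analytic open set, so it contains a general $\sigma$. Taking $\Omega=\mc X^\circ$ gives the last assertion.

Now let $\mc X'\to\mc X$ be the normalization of $\mc X$ in the algebraic closure of $\CC(\mc X)$ inside $\CC(\mc V\times\PP^1)$. Its branch locus is invariant. Every $\sigma$ lifts to $\mc X'$, so by the previous paragraph this cover has degree one. Hence $\ev$ has irreducible general fiber. The smooth map $\mc B_\kappa(\mc V)\to\mc R_\kappa$ then has irreducible general fiber, so its source is irreducible.

(2) The scheme $\mc B_1(\mc V)$ is smooth of pure dimension $\dim\mc V$. Let $(\sigma,t,\ell)$ be general in a component. Its image in $\mc R_1$ is general, so by Lemma \ref{finite} the line $\ell$ is isolated among the vertical lines through $\sigma(t)$. Also $\sigma$ is not contained in $\mc D$, since it can be deformed out of $\mc D$ with $\sigma(t)$ fixed. So $(\sigma,t,\ell)$ is isolated in its fiber over $\mc V$.
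\end{proof}

\subsection{The principal component}
\begin{Prop}
\label{principal}
There are connected components $\mc P_e\subset\mc G_e^{\un}$, for $e\geq 1$, with the following properties. Let $\mc V_e$ be the set of very free maps in $\mc P_e\cap\mc M_e$.
\begin{itemize}
\item[(a)] The evaluation $\mc V_e\times\PP^1\to\mc X$ is surjective.
\item[(b)] $\mc V_e$ is full.
\item[(c)] If $1\leq k\leq\kappa$ and $k<e$, then $\mc B_k(\mc V_{e-k})$ maps into $\mc P_e$.
\end{itemize}
\end{Prop}

Note that (a) makes $\mc V_e$ a dense open subset of the smooth variety $\mc P_e$.

\begin{proof}
\emph{Step 1: the case $e\leq e_*$.} Take a balanced $f\in U_e$, with $x=f(0)$ any prescribed point. Since $b(f)\leq a-1$, the bundles $f^*M_{d_j}\otimes\OO(a-1)$ are globally generated. They have rank at least two. So a general section of $f^*M_{d_j}\otimes\OO(a)$ with a prescribed nonzero value at $0$ vanishes nowhere. A tuple of nowhere vanishing sections defines a map $\sigma\in\mc M_e$. It is very free, since $\sigma^*T_{\mc X}$ is an extension of $f^*T_{\PP^n}$ by a quotient of $f^*M\otimes\OO(a)$. As $\mc M_e$ is irreducible, $\mc G_e^{\un}$ is connected. We let $\mc P_e=\mc G_e^{\un}$, and then (a) and (c) hold.

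Let $\Omega$ be a dense invariant open set. It is a fiber bundle over the simply connected space $\PP^n$. So if $\widehat\Omega$ is the preimage of the fiber $\Omega_x$ in the vector space $M_x$, then $\pi_1(\widehat\Omega)\to\pi_1(\Omega)$ is surjective. Choose general sections $G'$ of $f^*M\otimes\OO(a-1)$ and $G''$ of $f^*M\otimes\OO(a)$. Then $w\mapsto wG'(0)+G''(0)$ is a general affine line in $M_x$. By Zariski's theorem, loops on this line generate $\pi_1(\widehat\Omega)$. For small $\eps\neq 0$ the map $\sigma_\eps=(tG'+\eps G'',f)$ belongs to $\mc V_e$. As $\eps\to 0$, the maps $w\mapsto\sigma_\eps(\eps w)$ converge to the image of this line in $\mc X$, uniformly along the loops. This proves (b).

\emph{Step 2: the construction for $e>e_*$.} We argue by induction on $e$. By Lemma \ref{glue}(1), $\mc B_\kappa(\mc V_{e-\kappa})$ is irreducible. Let $\mc P_e$ be the component containing its image. Then (c) holds for $k=\kappa$.

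Given a point of $\mc X$, choose $\sigma\in\mc V_{e-\kappa}$ that passes through it at $t=t_0$ and meets $\mc X^\circ$. Attach a free vertical curve $R$ of degree $\kappa$ at another point of the domain. The map $u=\sigma\cup R$ satisfies $H^1(u^*T_{\mc X}(-2t_0))=0$. It therefore smooths to a very free map with the same value at $t_0$ \cite[II.7]{Ko}. This proves (a). For (b), choose $\sigma$ full for $\Omega\cap\mc X^\circ$ and attach $R$ in the same way. The smoothings converge to $\sigma$ locally uniformly away from the point of attachment, and we may choose the loops to avoid that point. So nearby smoothings are full for $\Omega$.

\emph{Step 3: a criterion.} It remains to prove (c) when $r=1$, $k=1$ and $e>e_*$. We first show the following.
\begin{itemize}
\item[$(*)$] Attach a vertical line $\ell$ and a free vertical conic $R$ to $\sigma\in\mc V_{e-3}$ at two different points of its domain. The resulting stable map belongs to $\mc P_e$.
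\end{itemize}
This map belongs to $\mc G_e^{\un}$. By induction $\sigma\cup\ell\in\mc P_{e-2}$, so $\sigma\cup\ell$ is a limit of members of $\mc V_{e-2}$. Since $\mc R_2\to\mc X$ is \'etale at $R$, the conic can be carried along in this deformation. Our map is thus in the closure of the image of $\mc B_2(\mc V_{e-2})$, which proves $(*)$.

\emph{Step 4: attaching a line.} Let $\mc B$ be a component of $\mc B_1(\mc V_{e-1})$. Let $u_0=\sigma\cup R$ come from a general point of $\mc B_2(\mc V_{e-3})$. By induction $u_0\in\mc P_{e-1}$. Its node maps to a general point of $\mc X$. Hence $R$ is free, the node does not map to $\mc D$, and the fiber of $\mc V_{e-3}\times\PP^1\to\mc X$ over a general point of $R$ is irreducible.

Let $\mc C$ be the universal curve over $\mc P_{e-1}$. The scheme $\mc C\times_{\mc X}\mc R_1$ is proper over $\mc P_{e-1}$ and contains $\mc B$. By Lemma \ref{glue}(2), the closure of $\mc B$ contains a point over $u_0$. This point consists of a point $q$ of the domain of $u_0$ and a vertical line $\ell$ through its image. The point $q$ is not the node, as it maps to $\mc D$. Attaching $\ell$ at $q$ gives a map $u_1\in\mc G_e^{\un}$ in the closure of the image of $\mc B$. It suffices to show that $u_1\in\mc P_e$.

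If $q$ lies on the domain of $\sigma$, this is $(*)$. Suppose that $q\in R$, and consider
\[
Y=(\mc V_{e-3}\times\PP^1)\times_{\mc X}R .
\]
The map $Y\to R$ is smooth with irreducible general fiber, so $Y$ is irreducible. It is surjective by (a). To $(\sigma',t,y)\in Y$ we associate the stable map obtained by gluing $R\cup\ell$ at $y$ to $\sigma'$ at $t$, with a contracted component inserted when $y=q$. This defines a morphism $Y\to\mc G_e^{\un}$. So $u_1$ is in the same connected component as a map $u_2$ in which $\sigma'$, $R$ and $\ell$ all meet one contracted component.

Since $R$ is free, $\mc R_2\to\mc X$ is \'etale at $(R,q)$. For $t'$ near $t$, the conic $R$ therefore deforms to a free vertical conic through $\sigma'(t')$. This exhibits $u_2$ as a limit of maps as in $(*)$. Hence $u_2$ and $u_1$ belong to $\mc P_e$.
\end{proof}

\subsection{Conclusion of the proof}
\begin{proof}[Proof of Theorem \ref{irred}]
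Recall that $r\leq 2$. We prove by induction on $e$ that if $\delta_e\geq 1$, then $\Sec_e(F)$ is irreducible and meets $\mc V_e$.

Suppose first that $e\leq e_*$. By Proposition \ref{pairs} and by (G2) applied to $\mc M_e$, we only need $\Sec_e(F)\neq\emptyset$. For $r=2$ this follows from \eqref{bdim}. For $r=1$ there is a positive height of expected dimension zero, and sections of that height exist by Corollary \ref{normal}. We go up from there one height at a time. By Proposition \ref{principal}(a) and Lemma \ref{glue}(2), $\mc B_1(\mc V_{e-1})$ is nonempty and dominates $\mc V_{e-1}$. So if $\Sec_{e-1}(F)$ is nonempty, we can attach a line to a general member and obtain a point of $(\mc P_e)_F$. By (G2), $(\mc V_e)_F\subset\Sec_e(F)$ is nonempty.

Now let $e>e_*$. Then $\delta_{e-k}\geq 1$ for $1\leq k\leq\kappa$, so the induction hypothesis applies to these heights.

We first show that $(\mc P_e)_F$ is nonempty and irreducible. Let $B$ be the set of $(\sigma,t,R)\in\mc B_\kappa(\mc V_{e-\kappa})$ with $\sigma\in(\mc V_{e-\kappa})_F$ and $\sigma(t)\in\mc X^\circ$. It is smooth over the irreducible variety $(\mc V_{e-\kappa})_F$. The general fiber is an irreducible curve, by Lemma \ref{glue}(1) and (G2). So $B$ is nonempty and irreducible. Since $(\mc P_e)_F$ is smooth by (G1), exactly one of its components contains the image of $B$. The automorphism group in (G2) preserves $B$, and so it fixes this component. As it acts transitively, there are no other components.

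It remains to show that every component $Y$ of $\Sec_e(F)$ meets $\mc P_e$. This is clear if $Q_e(F)$ is irreducible. Otherwise Lemma \ref{hart} gives a subvariety $\Delta$ of dimension $\delta_e-1$ in the closure of $Y$, disjoint from $\Sec_e(F)$. Using \eqref{strata}, write a general point of $\Delta$ as $(\sigma,E)$, where $\sigma\in\Sec_{e-k}(F)$ and $E$ is an effective divisor of degree $k\geq 1$. By properness it lifts to a stable map $u$ in the closure of $Y$ in $\mc G_e$. The map $u$ is $\sigma$ with a vertical tree attached at each point of $E$, of degree equal to the multiplicity of that point. We claim that $k\leq\kappa$ and that $u$ comes from $\mc B_k(\mc V_{e-k})$.

If $r=2$, then \eqref{bdim} forces $k=1$, with $\sigma$ general in $\Sec_{e-1}(F)$. So $\sigma\in\mc V_{e-1}$, and the tree is a single line.

If $r=1$, apply Theorem \ref{dimthm}(2) with $Z=\mc D$ and $s=2$. The pairs $(\sigma,E)$ with $\sigma$ contained in $\mc D$ have dimension at most $\delta_{e-k}-2+k=\delta_e-2$. So for our $\sigma$ the set $\sigma^{-1}(\mc D)$ is finite. Every simple point of $E$ carries a line and hence belongs to this set. If $E$ has $\rho$ multiple points, we obtain
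\[
\delta_e-1=\dim\Delta\leq\delta_{e-k}+\rho=\delta_e-k+\rho .
\]
Since $2\rho\leq k$, either $(k,\rho)=(1,0)$ or $(k,\rho)=(2,1)$, and equality holds. Thus $\sigma$ is general in $\Sec_{e-k}(F)$, and $\sigma\in\mc V_{e-k}$. In the first case the tree is a line. In the second case $E=2t$ with $t$ general, so no vertical line passes through $\sigma(t)$, and the tree is a smooth conic. This proves the claim.

By Proposition \ref{principal}(c), $u\in\mc P_e$. As $\mc P_e$ is open in $\mc G_e$, it meets $Y$.
\end{proof}

\end{document}
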